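\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{maincorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HS}{\mathbb H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\M}{\mathrm M}
\newcommand{\Cusp}{\mathrm S}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\T}{{}^{\mathrm t}}
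\newcommand{\be}{\mathbf e}
\newcommand{\eu}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Effective Modularity of\\ Symmetric Fourier-Jacobi Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A finite sum of Jacobi forms of weight $k$ that has the symmetries of a truncated Fourier-Jacobi expansion of genus $g$ comes from a Siegel modular form as soon as its precision exceeds $900gk$. We prove this in every genus and cogenus, independently of the level. The order $gk$ is optimal, and in the limit of large weight and genus we determine the constant up to a factor of $1.744$. The modularity theorem of Bruinier and Westerholt-Raum is the case of infinite precision.

\smallskip\noindent
\textbf{MSC 2020: Primary 11F46; Secondary 11F50, 32W05}
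\end{abstract}

\tableofcontents

\section*{Introduction}

Finitely many Fourier-Jacobi coefficients determine a Siegel modular form. We address the converse question: which finite lists of Jacobi forms occur at the beginning of a Fourier-Jacobi expansion? For infinite lists the answer is due to Bruinier and Westerholt-Raum~\cite{BR15}. They showed that the only constraint is a symmetry under $\GL_g(\Z)$, and obtained Kudla's modularity conjecture as a consequence. They observed that the same must then hold for all sufficiently long finite lists, and left open the problem of bounding the required length. We give a bound that has the optimal order in the weight and the genus.

Consider first the space $\M^{(g)}_k$ of scalar valued forms of even weight $k$ for $\Sp_{2g}(\Z)$, where $g\ge2$. Put $e(x)=\exp(2\pi i\operatorname{tr}x)$ and $t[u]=\T u\,t\,u$. A form $f\in\M^{(g)}_k$ has expansions
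\[
 f(\tau)=\sum_{m\ge0}\phi_m(\tau_1,z)\,e(m\tau_2)=\sum_{t\ge0}c(f;t)\,e(t\tau),
 \qquad \tau=\begin{pmatrix}\tau_1&z\\ \T z&\tau_2\end{pmatrix},\quad \tau_2\in\HS_1 .
\]
Each $\phi_m$ is a Jacobi form of weight $k$ and index $m$, and $c(f;t)=c(f;t[u])$ for $u\in\GL_g(\Z)$. A \emph{symmetric Fourier-Jacobi polynomial} of precision $B$ is a sum
\[
 F(\tau)=\sum_{0\le m<B}\phi_m(\tau_1,z)\,e(m\tau_2)
\]
of such Jacobi forms for which $c(F;t)=c(F;t[u])$ whenever both sides are defined, that is, whenever the bottom right entries of $t$ and $t[u]$ are less than $B$. These polynomials form a space $\FM^{(g)}_{k,<B}$. In terms of the Hermite constants $\gamma_d$, put
\[
 \eta_g=\max\big\{\gamma_d^{(h+1)/(h-1)}\,:\,2\le h\le g,\ d\le 2h\big\}\le\tfrac32 g .
\]

\begin{maintheorem}[Modularity of Symmetric Fourier-Jacobi Polynomials]
Let $g\ge2$ and $k\ge0$. The truncation map $\M^{(g)}_k\to\FM^{(g)}_{k,<B}$ is an isomorphism if
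\begin{equation}\label{eq:A}\tag{A}
 B>900\,gk ,
\end{equation}
and also if, for some $0<\eps\le\frac12$,
\begin{equation}\label{eq:B}\tag{B}
 B\ge(1+\eps)^2\,\frac{\eta_g}{4\pi}\Big(k+\frac{200\,g}{\eps^2}\Big).
\end{equation}
\end{maintheorem}

\begin{remark}
Theorem~\ref{thm:general} establishes the same bounds for every $k\in\frac12\Z_{\ge0}$, every cogenus $1\le l<g$, and every representation $\rho$ of $\Mp_{2g}(\Z)$ with finite image. In particular, they do not depend on $\rho$. Letting $B\to\infty$ gives a new proof of the main theorem of~\cite{BR15}.
\end{remark}

One might hope that symmetric polynomials of any precision are modular. This is false, and it fails at a precision of order $gk$.

\begin{maintheorem}[Optimality]
Let $g\ge6000$. For every sufficiently large even $k$ there is a scalar valued symmetric Fourier-Jacobi polynomial, of precision greater than $gk/(4\pi^2\eu)$, which is not the truncation of a Siegel modular form.
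\end{maintheorem}

Let $B(g,k)$ be the least precision beyond which all symmetric polynomials of cogenus $1$, for all $\rho$, are modular. The two theorems and the Kabatiansky-Levenshtein bound for $\gamma_d$ give
\[
 \frac{g}{4\pi^2\eu}\ \le\ \limsup_{k\to\infty}\frac{B(g,k)}{k}\ \le\ \big(1.744+o(1)\big)\frac{g}{4\pi^2\eu}
 \qquad(g\to\infty).
\]

\begin{remark}
Modularity of infinite symmetric series goes back, in genus $2$, to \cite{Aok00,IPY13,Bru15,Rau15}. After~\cite{BR15} it was extended to other arithmetic groups \cite{BR24,AIP24,Fan25}, to integral coefficients~\cite{Kra22}, and to other domains \cite{Xia22,Pol26,Rau26}. Pollack~\cite{Pol24} reproved the cuspidal case by a quantitative Sturm bound. Flores~\cite{Flo24} related modularity to the vanishing of a first cohomology group, and proved a vanishing theorem for sufficiently large weight. For a few groups of genus $2$, the dimension counts in \cite{Aok00,IPY13} yield an effective precision. To our knowledge, none of these works bounds the precision in general genus. Injectivity of the truncation map is governed by the slope of $\mathcal A_g$, for which see Tai~\cite{Tai82} and Bakker and Grushevsky~\cite{BG26}. Our contribution is surjectivity.
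\end{remark}

The algorithm proposed in~\cite{BR15} needs $\dim\M^{(g)}_k$ as an input in order to know when to stop. Our bound removes this requirement.

\begin{maincorollary}[Computation of Siegel Modular Forms]
For all $g$, $k$, and $\rho$, the dimension of $\M^{(g)}_k(\rho)$ and the Fourier coefficients of a basis can be computed by finite linear algebra from vector valued elliptic modular forms.
\end{maincorollary}

The proof of the main theorem has three parts. First, we attach to a symmetric polynomial $F$ a translate $F_v$ for each primitive vector $v$ of the period lattice $\Z^{2g}$. Symmetry implies that $F_v$ and $F_x$ are close wherever $v$ and $x$ are short and symplectically orthogonal. Since $g\ge2$, any two short vectors are orthogonal to a third vector that is nearly as short. Hence all $F_v$ with short $v$ are close to each other. Second, for cuspidal $F$ of large weight, we glue these translates by a partition of unity and correct the result by H\"ormander's estimate for $\bar\partial$. This produces a cusp form whose truncation is closer to $F$ than $0$ is, which forces surjectivity. Third, we remove the restrictions on weight, cuspidality, and cogenus. These reductions change $\rho$, so it is essential that all estimates are uniform in $\rho$.

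Section~\ref{sec:prelim} collects facts about modular forms, Jacobi forms, and the period lattice. In Section~\ref{sec:poly} we define symmetric polynomials in general, bound their vanishing order, and prove the optimality theorem. Section~\ref{sec:approx} contains the analytic estimates. Modularity is proved in Section~\ref{sec:mod}, and the corollary in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Siegel modular forms}

Let $\Gamma=\Mp_{2g}(\Z)$. Its elements are pairs of a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Sp_{2g}(\Z)$ and a holomorphic square root $\omega$ of $\det(c\tau+d)$. A \emph{type} is a representation $\rho$ of $\Gamma$ with finite image on a finite dimensional complex space $V(\rho)$. We fix an invariant inner product on $V(\rho)$. For $k\in\frac12\Z$ and $f:\HS_g\to V(\rho)$ put
\[
 (f|\gamma)(\tau)=\omega(\tau)^{-2k}\rho(\gamma)^{-1}f(\gamma\tau),\qquad
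 |f|(\tau)=\det(y)^{k/2}\,\|f(\tau)\|_{V(\rho)},\qquad y=\Im\tau .
\]
The pointwise norm of $f|\gamma$ at $\tau$ is $|f|(\gamma\tau)$. We write $\M^{(g)}_k(\rho)$ and $\Cusp^{(g)}_k(\rho)$ for the spaces of modular forms and cusp forms. They vanish for $k<0$.

For $u\in\GL_g(\Z)$, let $\rot(u)$ denote either element of $\Gamma$ over $\left(\begin{smallmatrix}u&0\\0&\T u^{-1}\end{smallmatrix}\right)$. These elements and the integral translations act term by term on formal Fourier series. The element $\rot(u)$ sends a term of index $t$ to a term of index $t[u]$.

\subsection{Siegel-Jacobi forms}\label{ssec:theta}

The group $\Gamma$ acts from the right on the lattice $\Lambda=\Z^{2g}$ of row vectors. The Jacobi group $\Gamma_l\subset\Gamma$ consists of the elements that fix each of the last $l$ standard basis vectors. With $h=g-l$, we have $\Gamma_l=\Mp_{2h}(\Z)\ltimes H$. The Heisenberg group $H$ is generated by the integral translations whose upper left $h\times h$ block vanishes and by the elements $\rot\left(\begin{smallmatrix}1_h&0\\ *&1_l\end{smallmatrix}\right)$, all taken with $\omega=1$. Let $\tau_1\in\HS_h$ and $\tau_2\in\HS_l$ be the diagonal blocks of $\tau$.

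From now on we absorb the factor $e(m\tau_2)$ into the Jacobi form. Thus a \emph{Jacobi form} of weight $k$, type $\rho$, and index $0\le m\in\mathrm{Sym}_l(\Q)$ is a $\Gamma_l$-invariant function on $\HS_g$ given by an absolutely convergent Fourier series over matrices $t\ge0$ with lower right block $m$. It is a cusp form if only positive definite $t$ occur. Since $\Gamma_l$ contains all integral translations, the denominators of the $t$ that occur are bounded in terms of $\rho$.

We recall the theta decomposition (see~\cite[\S3]{Zie89}) in a form that allows for types and degenerate indices. Every rational $t\ge0$ with lower right block $m$ has the form
\[
 t(n,x)=\begin{pmatrix}n+xm\T x&xm\\ m\T x&m\end{pmatrix},\qquad x\in\mathrm{Mat}_{h,l}(\Q).
\]
Here $n=n(t)\ge0$ is the Schur complement, and $x$ is unique modulo the solutions of $xm=0$. Let $U$ be the space of $H$-invariant formal series $\theta=\sum_x\theta(x)\,e(t(0,x)\tau)$ with coefficients in $V(\rho)$. As $\rho$ has finite image, the functions $x\mapsto\theta(x)$ are supported on a fixed lattice and are periodic under a fixed sublattice of finite index. So $U$ is a finite dimensional space of theta series with characteristics, attached to the definite form that $m$ induces modulo its radical. By the theta transformation formula there is a type $\sigma$ of $\Mp_{2h}(\Z)$ on $U$ such that $\theta|\gamma=\sigma(\gamma)^{-1}\theta$ in weight $\frac12\rk m$ and type $\rho$. If $\rho$ is trivial and $m$ is positive definite and half-integral, then $\dim U=\det(2m)^h$.

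An $H$-invariant formal series $\psi$ over the matrices $t(n,x)$ can be written uniquely as $\sum_n e(n\tau_1)\theta_n$ with $\theta_n\in U$. Let $\psi^\flat$ be the same expression, viewed as a $U$-valued series on $\HS_h$. An element of $U$ is determined by finitely many values $\theta(x)$. Hence $\psi$ and $\psi^\flat$ both converge absolutely as soon as the subseries of $\psi$ with fixed $x$ does, for each $x$. The map that sends a $U$-valued function $G$ on $\HS_h$ to $\tau\mapsto G(\tau_1)(\tau)$ is injective. It intertwines the action of $\Mp_{2h}(\Z)$ in weight $k-\frac12\rk m$ and type $\sigma$ with the action in weight $k$ and type $\rho$. Therefore $\psi\mapsto\psi^\flat$ identifies the Jacobi forms of index $m$ with $\M^{(h)}_{k-\frac12\rk m}(\sigma)$.

\subsection{Poincar\'e series}

For $\tau_0\in\HS_h$ put
\[
 K_k(\tau)=\det\Big(\frac{\tau-\bar\tau_0}{2i}\Big)^{-k},\qquad \frac{|K_k|(\tau)}{|K_k|(\tau_0)}=\vartheta(\tau)^k .
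\]
Then $\vartheta(\tau)<1$ for $\tau\ne\tau_0$. For $k>2h$ the series $\sum_{\gamma\in\Sp_{2h}(\Z)}\vartheta(\gamma\tau)^k$ converges locally uniformly, and the Poincar\'e series formed from $K_k$ are cusp forms. This is due to Godement; see~\cite[\S6]{Kli90}. We also use the asymptotic dimension formula for trivial type~\cite[\S2]{Tai82}: for even $k\to\infty$,
\begin{equation}\label{eq:tai}
 \dim\M^{(h)}_k\sim\dim\Cusp^{(h)}_k\sim c_h\,k^{h(h+1)/2},\qquad
 \frac{c_h}{c_{h-1}}=\frac{2^{h-1}(h-1)!\,\zeta(2h)}{(2\pi)^{2h}} .
\end{equation}
Let $Z\subset\Mp_{2h}(\Z)$ be the preimage of $\{\pm1\}$. It is central. For a type $\sigma$, let $\sigma_k$ be the largest subrepresentation on which the weight $k$ slash action of $Z$ is trivial.

\begin{lemma}\label{la:poincare}
Let $h\ge2$.
\begin{enumerate}
\item[(i)] For each $\tau_0\in\HS_h$ there is a cusp form of weight $2h+1$, of some type, that does not vanish at $\tau_0$.
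\item[(ii)] As $k\to\infty$ in $\frac12\Z$, both $\dim\Cusp^{(h)}_k(\sigma)$ and $\dim\M^{(h)}_k(\sigma)$ equal $(c_h+o(1))\,k^{h(h+1)/2}\dim\sigma_k$, uniformly in $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Sum $K_{2h+1}|\gamma$ over a principal congruence subgroup of large level. At $\tau_0$ the term $\gamma=1$ dominates. Take the vector of all translates of this sum under $\Sp_{2h}(\Z)$.

(ii) We may assume that $\sigma=\sigma_k$. Choose $\tau_0$ with stabilizer $Z$, and $k_0>2h$ with $\sum_{\gamma\notin Z}\vartheta(\gamma\tau_0)^{k_0}<1$. Choose $k_1,k_2\in[k_0,k_0+2)$ with $k_1\equiv k\equiv-k_2\pmod2$. The endomorphism $w\mapsto\sum_\gamma((K_{k_1}w)|\gamma)(\tau_0)$ of $V(\sigma)$ is invertible, because the terms with $\gamma\in Z$ dominate. So there are $\dim\sigma$ forms in $\M_{k_1}(\sigma)$ whose values at $\tau_0$ are a basis, and likewise in $\M_{k_2}(\sigma^\vee)$. Multiplying by the former and pairing with the latter gives injections
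\[
 (\Cusp_{k-k_1})^{\dim\sigma}\hookrightarrow\Cusp_k(\sigma)\subset\M_k(\sigma)\hookrightarrow(\M_{k+k_2})^{\dim\sigma}.
\]
Now apply~\eqref{eq:tai}.
\end{proof}

\subsection{The period lattice}\label{ssec:lattice}

Let $\langle\,,\rangle$ be the standard symplectic form on $\Lambda$. The symbols $v\perp x$ and $v^\perp\subset\Lambda$ always refer to this form. For $\tau\in\HS_g$ and $v=(c,d)$ put
\[
 Q_\tau(v)=|v|^2=(c\tau+d)\,y^{-1}\,\T(c\bar\tau+d).
\]
We often omit $\tau$. We have $Q_{\gamma\tau}(v)=Q_\tau(v\gamma)$ for $\gamma\in\Sp_{2g}(\R)$, and $Q_{i1_g}$ is the standard Euclidean form. Hence $\Lambda$ has covolume $1$, and $\langle\,,\rangle$ identifies it isometrically with its dual. A primitive sublattice therefore has the same covolume as its symplectic complement. For primitive vectors $v\ne\pm w$ we get $\covol(v^\perp)=|v|$ and $\covol(v^\perp\cap w^\perp)\le|v||w|$.

The minimum of $Q$ on the nonzero vectors of a lattice $L$ of rank $d$ satisfies $\min L\le\gamma_d\covol(L)^{2/d}$. The known values of $\gamma_d$ for $d\le8$ and Minkowski's bound $\gamma_d\le1+d/4$ (see \cite{CS99,MH73}) show that $\gamma_d\le2^{(h-1)/2}$ and $\gamma_d\le\frac34h$ whenever $h\ge2$ and $d\le2h$. Put $\alpha=\eta_g^{1/(g+1)}$. It follows that
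\begin{equation}\label{eq:alpha}
 1\le\alpha\le\sqrt2,\qquad \eta_g\le\tfrac32g .
\end{equation}
Since $\gamma_d\le\alpha^{g-1}$ for $d\le2g$, we have
\begin{equation}\label{eq:hermite}
\begin{gathered}
 \min\Lambda\le\alpha^{g-1},\qquad
 \min v^\perp\le\alpha^{g-1}Q(v)^{1/(2g-1)},\\
 \min(v^\perp\cap w^\perp)\le\alpha^{g-1}(|v||w|)^{1/(g-1)} .
\end{gathered}
\end{equation}
The Kabatiansky-Levenshtein bound $\gamma_d\le(1.744+o(1))\,d/(2\pi\eu)$, see~\cite[Ch.~1]{CS99}, gives $\eta_g\le(1.744+o(1))\,g/(\pi\eu)$.

Let $v_0=(0,\dots,0,1)$, and decompose $\tau$ with $l=1$. Put
\[
 s=1/Q_\tau(v_0)=\Im\tau_2-(\Im\tau_1)^{-1}[\Im z].
\]
Then $\tau_1$, $z$, $\Re\tau_2$, and $s>0$ are coordinates on $\HS_g$, and $\det y=s\det\Im\tau_1$. The invariant measure has the form
\begin{equation}\label{eq:measure}
 d\mu=s^{-g-1}\,ds\;d\Re\tau_2\;d\nu(\tau_1,z).
\end{equation}
For $\xi\in\R$ and $\lambda\ge1$, let $T^{\xi,\lambda}$ be the map that adds $\xi$ to $\Re\tau_2$ and divides $s$ by $\lambda$. The stabilizer of $\{\pm v_0\}$ preserves $s$ and commutes with translations of $\tau_2$, so it commutes with $T^{\xi,\lambda}$. For a primitive vector $x=v_0\gamma$ we may thus define $T_x^{\xi,\lambda}=\gamma^{-1}T^{\xi,\lambda}\gamma$.

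\begin{lemma}\label{la:move}
If $\tau'=T_x^{\xi,\lambda}\tau$, then $Q_{\tau'}(x)=\lambda Q_\tau(x)$, and $Q_\tau\le Q_{\tau'}\le\lambda Q_\tau$ on $x^\perp$.
\end{lemma}

\begin{proof}
We may take $x=v_0$, and then the first claim is the definition. For $(c,d)\in v_0^\perp$ the last entry of $c$ vanishes, so $c\tau+d$ does not involve $\tau_2$. Let $E_{gg}$ be the matrix unit. We have $y'=y-(1-\lambda^{-1})sE_{gg}$ and $y\ge sE_{gg}$. Hence $y/\lambda\le y'\le y$.
\end{proof}

Let $G$ be holomorphic on $\HS_g$, let $x=v_0\gamma$, and suppose that $G|\gamma^{-1}$ is periodic in $\tau_2$. Expanding it in the exponentials $e(m\tau_2)$ and applying $|\gamma$ gives the \emph{expansion $G=\sum_mG_m$ along $x$}, which does not depend on $\gamma$. Write $A_x$ for the operator that averages a function over a period of the flow $\xi\mapsto T_x^{\xi,1}$. Parseval's identity gives
\begin{equation}\label{eq:parseval}
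 (A_x|G|^2)(T_x^{0,\lambda}\tau)=\sum_m a_m\,(s/\lambda)^k\exp(-4\pi ms/\lambda),\qquad s=1/Q_\tau(x),
\end{equation}
where $a_m\ge0$ depends only on $G_m$ and on the coordinates $(\tau_1,z)$ of $\gamma\tau$. If $x=v_0$ and $G_m$ is a Jacobi cusp form, then $a_m$ is its Petersson density, which is a bounded function of $(\tau_1,z)$.

\section{Symmetric Fourier-Jacobi Polynomials}\label{sec:poly}

Write $\be_1,\be_2,\dots$ for the standard column vectors. For $0\le m\in\mathrm{Sym}_l(\Q)$, let
\[
 d_j(m)=\min\{m[\be_j+w]\,:\,w\in\R\be_{j+1}+\dots+\R\be_l\},\qquad 1\le j\le l,
\]
be the squared Gram-Schmidt lengths. Let $I_{l,B}$ be the set of $m$ with $d_j(m)<B$ for all $j$. For $l=1$ this is the condition $m<B$.

\begin{definition}\label{def:poly}
Let $1\le l<g$ and $B>0$. Let $F=(\phi_m)_{m\in I_{l,B}}$ be a family of Jacobi forms of weight $k$, type $\rho$, and index $m$. If the lower right block $m$ of $t\ge0$ lies in $I_{l,B}$, let $c(F;t)$ be the coefficient of $\phi_m$ at $t$. We call $F$ a \emph{symmetric Fourier-Jacobi polynomial} of cogenus $l$ and precision $B$ if
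\begin{equation}\label{eq:sym}
 \big(c(F;t)\,e(t\tau)\big)\big|\rot(u)=c(F;t[u])\,e(t[u]\tau)
\end{equation}
for all $t$ and all $u\in\GL_g(\Z)$ for which both coefficients are defined. The space of these families is denoted by $\FM^{(g,l)}_{k,<B}(\rho)$.
\end{definition}

For $l=1$ this is the notion introduced in~\cite{BR15}, and for $B=\infty$ it is that of a symmetric formal Fourier-Jacobi series. By size reduction, a unipotent lower triangular integral matrix moves any $m\in I_{l,B}$ to an element of $I_{l,B}$ with diagonal entries below $(l+3)B/4$. So for finite $B$ a polynomial is determined by finitely many Jacobi forms, and $\FM^{(g,l)}_{k,<B}(\rho)$ is finite dimensional.

We use~\eqref{eq:sym} to extend $c(F;\cdot)$ to the $\GL_g(\Z)$-orbit of its domain. We call $F$ \emph{modular} if it is the truncation of a Siegel modular form. Until Lemma~\ref{la:cogenus}, all polynomials have cogenus $1$, and we identify $F$ with the function $\sum_{m<B}\phi_m$. We call it \emph{cuspidal} if $\phi_0=0$. Every degenerate $t$ is equivalent to one with $t[\be_g]=0$, so in this case all $\phi_m$ are cusp forms.

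\begin{lemma}\label{la:swap}
A sum $F=\sum_{m<B}\phi_m$ of Jacobi forms is symmetric if \eqref{eq:sym} holds for $u=-1$ and for the permutation matrix $u_0$ that exchanges $\be_{g-1}$ and $\be_g$.
\end{lemma}

\begin{proof}
If $u\be_g=\be_g$, then $\rot(u)\in\Gamma_1$ and \eqref{eq:sym} holds. Now fix $t$ and $u$ with $t[\be_g]<B$ and $t[u\be_g]<B$. Choose a primitive sublattice $P\subset\Z^g$ of rank $2$ containing $\be_g$ and $u\be_g$. We claim that these two vectors are joined by a chain of primitive vectors $d\in P$ with $t[d]<B$, in which neighbors are opposite or form a basis of $P$.

This is Gauss reduction. Complete a primitive $d$ to a basis $d,d'$ with $t[d']$ minimal. If $t[d']<t[d]$, move to $d'$. Otherwise the basis is reduced and $d$ is a minimal vector. So both ends are joined to minimal primitive vectors. Two such vectors agree up to sign or form a basis, unless $t$ vanishes on $P$, in which case Euclid's algorithm provides the chain.

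Suppose that neighbors $d,d'$ form a basis, and that \eqref{eq:sym} holds for $t$ and all $u'$ with $u'\be_g=d$. Choose such a $u'$ with $u'\be_{g-1}=d'$. Then \eqref{eq:sym} holds for $u'u_0$, and hence for every matrix with last column $d'$. Opposite neighbors are handled by $-1$.
\end{proof}

\subsection{Translates and vanishing orders}

A symmetric polynomial $F$ is invariant under $\Gamma_1$ and $\rot(-1)$. For a primitive vector $v=v_0\gamma$ we may therefore put
\[
 F_v=F|\gamma,\qquad\text{so that}\quad F_{-v}=F_v,\quad F_v|\gamma'=F_{v\gamma'} .
\]
Let $P_xG$ be the sum of the terms of index $m<B$ in the expansion of $G$ along $x$. If $F$ is the truncation of a modular form $f$, then $F_v=P_vf$.

\begin{lemma}\label{la:commute}
If $v\perp x$ are primitive, then $F_v$ has an expansion along $x$, and $P_xF_v=P_vF_x$.
\end{lemma}

\begin{proof}
Every isotropic sublattice lies in a primitive Lagrangian one, and $\Gamma$ is transitive on the latter. So we may assume that $v=(0,\T d)$ and $x=(0,\T d')$. Then $v=v_0\rot(u)$ for any $u$ with $ud=\be_g$, and \eqref{eq:sym} gives
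\begin{equation}\label{eq:Fv}
 F_v=\sum_{t[d]<B}c(F;t)\,e(t\tau).
\end{equation}
In the expansion along $x$, the term at $t$ has index $t[d']$. Hence both sides equal the sum over all $t$ with $t[d]<B$ and $t[d']<B$.
\end{proof}

The \emph{order} of a nonzero polynomial or modular form is the least $m$ with $\phi_m\ne0$. The next proof applies the maximum principle along a short period. For modular forms this is the method of Bakker and Grushevsky~\cite{BG26}, who trace it to Eichler and Freitag.

\begin{lemma}\label{la:order}
A nonzero symmetric polynomial of weight $k\ge0$ has order at most $\eta_gk/4\pi$. The same is true of a nonzero modular form.
\end{lemma}

\begin{proof}
It suffices to treat a polynomial $F$ of order $m>0$. The theta decomposition shows that $k>0$. After lowering the precision we may assume that $F=\phi_m$, which is a cusp form. Then $|F|^2=a_m(\tau_1,z)\,s^k\exp(-4\pi ms)$ is bounded. Maximizing in $s$, we see that $\sup|F|$ equals the supremum over the points with $Q_\tau(v_0)=R_0:=4\pi m/k$.

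Suppose that $R_0>\eta_g=\alpha^{g+1}$. Then $\alpha^{g-1}R_0^{1/(2g-1)}=R_0/\lambda$ for some $\lambda>1$. By~\eqref{eq:hermite}, at each of the above points $\tau$ there is a primitive $x\perp v_0$ with $Q_\tau(x)\le R_0/\lambda$. By symmetry, $c(F;t)=0$ whenever $t[d']<m$ for some primitive $d'$. So \eqref{eq:Fv} shows that the expansion of $F$ along $x$ has no terms of index below $m$. The maximum principle in the variable $\tau_2$ attached to $x$ gives
\[
 |F|(\tau)\le\lambda^{k/2}\exp\Big(-\frac{2\pi m(1-\lambda^{-1})}{Q_\tau(x)}\Big)\sup_\xi|F|(T_x^{\xi,\lambda}\tau)
 \le(\lambda\eu^{1-\lambda})^{k/2}\sup|F| .
\]
Since $\lambda\eu^{1-\lambda}<1$, this forces $F=0$.
\end{proof}

\subsection{Asymptotic dimensions}

The optimality theorem follows by counting unknowns and equations. The count of the unknowns is Tai's~\cite{Tai82}.

\begin{theorem}\label{thm:optimal}
Let $g\ge6000$, and define $\beta$ by $4\pi^2\beta=(4\zeta(2g)\,g!)^{1/g}$, so that $\beta>g/(4\pi^2\eu)$. For trivial type and all sufficiently large even $k$ we have $\dim\FM^{(g,1)}_{k,<\beta k}>\dim\M^{(g)}_k$.
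\end{theorem}

\begin{proof}
Put $N=g(g+1)/2$ and $C_0=c_g$. For even $k$, the group $Z\subset\Mp_{2(g-1)}(\Z)$ acts on functions on $\HS_g$ through $z\mapsto\pm z$. Among the theta series of integral index $m>0$, those that are even in $z$ form a space of dimension at least $\frac12(2m)^{g-1}$. By Lemma~\ref{la:poincare}(ii), the sums of Jacobi cusp forms of indices $0<m<\beta k$ form a space of dimension at least $(C_1+o(1))k^N$, where
\[
 C_1=2^{g-2}c_{g-1}\beta^g/g=2C_0
\]
by~\eqref{eq:tai}.

For such a sum, \eqref{eq:sym} holds for $u=-1$. For $u=u_0$ it amounts to one identity between Jacobi forms for each positive definite half-integral index $\left(\begin{smallmatrix}m_1&r/2\\ r/2&m_2\end{smallmatrix}\right)$ with $m_1,m_2<\beta k$. By Lemma~\ref{la:poincare}(ii), the number of linear conditions is at most
\[
 (c_{g-2}+o(1))\,k^{N-2g+1}\sum_{m_1,m_2,r}(4m_1m_2-r^2)^{g-2}=(C_2+o(1))\,k^N .
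\]
Here, by comparison with an integral,
\[
 C_2=\frac{2^{2g-3}c_{g-2}\,\beta^{2g-1}J}{(g-\frac12)^2},\qquad
 J=\int_{-1}^1(1-x^2)^{g-2}dx\le\sqrt{\frac{\pi}{g-2}} .
\]
Using \eqref{eq:tai} again, we find for $g\ge6000$ that
\[
 \frac{C_0C_2}{C_1^2}=\frac{\zeta(2g)}{\zeta(2g-2)}\cdot\frac{g(g-1)}{(g-\frac12)^2}\cdot\frac{4gJ}{4\pi^2\beta}\le4\eu J<\frac14 .
\]
Thus $C_2<C_0$ and $C_1-C_2>C_0$. Lemma~\ref{la:swap} completes the proof.
\end{proof}

\section{Approximation by Siegel Modular Forms}\label{sec:approx}

Throughout this section we fix $0<\eps\le\frac12$, a type $\rho$, and a weight $k$ with
\[
 \kappa:=k-g-1\ge180\,g/\eps^2 .
\]
We put
\[
 \lambda=1+\eps,\qquad r=\alpha^g,\qquad R=\lambda^2\eta_g=\lambda^2\alpha r,\qquad B=\frac{\kappa R}{4\pi},\qquad a=\frac{g+1}{r},\qquad D=\eu^g .
\]
Our aim is to show that cuspidal polynomials of this precision $B$ are modular. All constants will be powers of $D>7$. From \eqref{eq:alpha} and $g\ge2$ we obtain
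\begin{equation}\label{eq:num}
 1+\sqrt{\pi R/a}\le1+4\sqrt g\le D,\qquad \tfrac94(g+1)\le D,\qquad aR\le5g,\qquad \lambda\alpha\le\tfrac94 .
\end{equation}
The letters $v,w,x$ denote primitive vectors. The set of \emph{short} vectors at $\tau$ is $S=\{v:Q_\tau(v)\le\lambda r\}$. Note that $\lambda r\le R/\lambda$.

\subsection{Weights}

The number of short vectors is unbounded near the cusps, and this is an obstacle to uniformity in $\rho$. We compensate for it by weights built from Gaussian sums, which we handle as in Banaszczyk~\cite{Ban93}. For a sublattice $L\subset\Lambda$ put $\Theta(L)=\sum_{\ell\in L}\exp(-aQ(\ell))$.

\begin{lemma}\label{la:gauss}
Let $L\subset\Lambda$ be a nonzero sublattice.
\begin{enumerate}
\item[(i)] If $Q(v)\le R$, then $\Theta(L)\le D\,\Theta(L\cap v^\perp)$.
\item[(ii)] The product $\covol(L)\,\Theta(L)$ is at least $(\pi/a)^{\rk L/2}$, and it does not decrease when $Q$ increases on $L\otimes\R$.
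\item[(iii)] At least $\Theta(L)/(g+1)$ elements $\ell\in L$ satisfy $Q(\ell)\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=\rk L$, and let $Q^*$ be the dual form on the dual lattice $L^*$. For $\ell_0\in L\otimes\R$, Poisson summation gives
\[
 \sum_{\ell\in L}\exp(-aQ(\ell+\ell_0))=\frac{(\pi/a)^{d/2}}{\covol(L)}\sum_{\ell^*\in L^*}\exp\big(-\pi^2Q^*(\ell^*)/a\big)\,e(\ell^*(\ell_0)).
\]
This proves (ii). It also shows that the Gaussian sum over a translate of a lattice is at most the sum over the lattice itself.

For $j\in\Z$, the set of $\ell\in L$ with $\langle\ell,v\rangle=j$ is empty or a translate of $L\cap v^\perp$. Its affine span has distance at least $|j|/|v|$ from $0$. Hence $\Theta(L)\le\Theta(L\cap v^\perp)\sum_j\exp(-aj^2/R)$. The last sum is at most $1+\sqrt{\pi R/a}$, which proves (i).

Finally, the formula shows that $a^{d/2}\Theta(L)$ increases with $a$. Differentiating gives
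\[
 \sum_{\ell\in L} aQ(\ell)\exp(-aQ(\ell))\le g\,\Theta(L).
\]
As $ar=g+1$, the terms with $Q(\ell)>r$ contribute at most $\frac g{g+1}\Theta(L)$ to $\Theta(L)$. Each remaining term is at most $1$, which proves (iii).
\end{proof}

Define functions on $\HS_g$ by
\[
 W_v=\frac{\sqrt r}{|v|\,\Theta(v^\perp)},\qquad W'_v=\frac{\sqrt r}{|v|\,\Theta(\Lambda)} .
\]
They satisfy $W_{v\gamma}(\tau)=W_v(\gamma\tau)$, and likewise for $W'$.

\begin{lemma}\label{la:weights}
The weights have the following properties.
\begin{enumerate}
\item[(i)] The function $W_v$ is bounded, and $W'_v\le W_v$. If $Q(v)\le R$, then $W_v\le DW'_v$.
\item[(ii)] We have $\sum_{Q(v)\le R}W_v\le D^7$.
\item[(iii)] We have $\sum_xW'_x\ge D^{-3}$ if $x$ runs through any one of the sets
\begin{align*}
 &\{x:Q(x)\le r\},\\
 &\{x\in S:x\perp v\}&&\text{for a given $v$ with $Q(v)\le R$},\\
 &\{x: Q(x)\le R/\lambda,\ x\perp v,\ x\perp w\}&&\text{for given $v,w\in S$}.
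\end{align*}
\item[(iv)] Let $\tau'=T_x^{\xi,\lambda'}\tau$ with $\lambda'\ge1$. Then $W_x(\tau')\le W_x(\tau)\le\sqrt{\lambda'}\,W_x(\tau')$. If moreover $v\perp x$, $Q_\tau(v)\le R$, and $Q_{\tau'}(x)\le R$, then $W_v(\tau)\le\sqrt{\lambda'}\,D^2\,W_v(\tau')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|v|\Theta(v^\perp)\ge|v|\Theta(\Z v)\ge\sqrt{\pi/a}$ by Lemma~\ref{la:gauss}(ii). The other claims follow from $v^\perp\subset\Lambda$ and Lemma~\ref{la:gauss}(i).

For (ii) and (iii), let $L$ be a primitive sublattice, and let $n(L,r')$ be the number of its nonzero elements with $Q\le r'$. A primitive vector $x$ has $\lfloor\sqrt{r'}/|x|\rfloor$ positive multiples in this range. Hence
\begin{equation}\label{eq:count}
 n(L,r')\le\sum_{x\in L,\ Q(x)\le r'}\frac{\sqrt{r'}}{|x|}\le2\,n(L,r').
\end{equation}
Since $n(\Lambda,R)\le\exp(aR)\,\Theta(\Lambda)\le D^5\Theta(\Lambda)$ and $r\le R$, the sum in (ii) is at most $2D^6$.

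In (iii), the pair $(L,r')$ is $(\Lambda,r)$, $(v^\perp,\lambda r)$, or $(v^\perp\cap w^\perp,\lambda\alpha r)$. In each case $n(L,r')>0$. This follows from \eqref{eq:hermite} and the inequalities
\[
 \alpha^{g-1}\le r,\qquad \alpha^{g-1}(\lambda^2\alpha^{g+1})^{\frac1{2g-1}}\le\lambda r,\qquad \alpha^{g-1}(\lambda\alpha^g)^{\frac1{g-1}}\le\lambda\alpha r,
\]
which hold since $g\ge2$; if $w=\pm v$, use $v$ itself. So $n(L,r')\ge2$, and Lemma~\ref{la:gauss}(iii) gives $n(L,r')\ge\frac23\Theta(L)/(g+1)$. Also $\sqrt{r/r'}\ge\frac23$ by~\eqref{eq:num}. Now \eqref{eq:count}, \eqref{eq:num}, and at most two applications of Lemma~\ref{la:gauss}(i) yield
\[
 \sum_x\frac{\sqrt r}{|x|}\ge\frac{4\,\Theta(L)}{9(g+1)}\ge\frac{\Theta(L)}D\ge\frac{\Theta(\Lambda)}{D^3}.
\]

(iv) By Lemma~\ref{la:move}, the form $Q$ increases on $x^\perp$ when we pass from $\tau$ to $\tau'$, by a factor of at most $\lambda'$. As $\covol(x^\perp)=|x|$, the first inequality is Lemma~\ref{la:gauss}(ii). The second holds because $\Theta(x^\perp)$ does not increase. Under the additional hypotheses we have
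\[
 \Theta_{\tau'}(\Lambda)\le D\,\Theta_{\tau'}(x^\perp)\le D\,\Theta_\tau(x^\perp)\le D\,\Theta_\tau(\Lambda).
\]
Hence $W_v(\tau)\le DW'_v(\tau)\le\sqrt{\lambda'}D^2W'_v(\tau')\le\sqrt{\lambda'}D^2W_v(\tau')$.
\end{proof}

In particular, $W_{v_0}$ is independent of $\Re\tau_2$ and nondecreasing in $s$.

\subsection{A norm on cuspidal polynomials}

An integral sign without a domain means $\int_{\Gamma\backslash\HS_g}\cdots\,d\mu$. We use the following form of unfolding. Let $i$ run through the primitive vectors, or through the orthogonal pairs of primitive vectors, and let $x=x(i)$ be the entry of $i$ in a fixed position. Let $\varphi_i\ge0$ be measurable functions with $\varphi_{i\gamma}(\tau)=\varphi_i(\gamma\tau)$. Then
\begin{equation}\label{eq:unfold}
 \int\sum_i\varphi_i\circ T_x^{\xi,\lambda'}=\lambda'^{\,-g}\int\sum_i\varphi_i .
\end{equation}
Indeed, each $\Gamma$-orbit of indices unfolds to an integral over the quotient of $\HS_g$ by the stabilizer of $i$. The map $T_x^{\xi,\lambda'}$ commutes with this stabilizer, and its effect on the measure is read off from~\eqref{eq:measure}. In particular, replacing $\varphi_i$ by $A_x\varphi_i$ does not change the integral.

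In the rest of this section, $F$ is a cuspidal element of $\FM^{(g,1)}_{k,<B}(\rho)$. Put
\[
 \|F\|^2=\int\sum_vW_v\,|F_v|^2 .
\]
By unfolding, \eqref{eq:measure}, and \eqref{eq:parseval}, this is a positive constant times
\begin{equation}\label{eq:norm}
 \sum_{0<m<B}\int_{\mathcal F}a_m(\tau_1,z)\int_0^\infty W_{v_0}\,s^\kappa\exp(-4\pi ms)\,ds\,d\nu ,
\end{equation}
where $\mathcal F$ is a fundamental domain for the Jacobi group in the variables $(\tau_1,z)$. The functions $a_m$ and $W_{v_0}$ are bounded and $\nu(\mathcal F)<\infty$. So $\|\cdot\|$ is a Hilbert norm on the space of cuspidal polynomials.

\begin{lemma}\label{la:head}
We have $\|F\|^2\le2\int\sum_{Q(v)\le R}W_v|F_v|^2$.
\end{lemma}

\begin{proof}
The condition $Q(v)\le R$ restricts \eqref{eq:norm} to $s\ge1/R$. Put $s_m=\kappa/(4\pi m)>1/R$. For $0<\delta<1$ we have $(1+\delta)\eu^{-\delta}\ge(1-\delta)\eu^{\delta}$. As $W_{v_0}$ is nondecreasing in $s$, the inner integrand is at least as large at $(1+\delta)s_m$ as at $(1-\delta)s_m$. So the range $s\ge s_m$ contributes at least half of the integral.
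\end{proof}

The next estimate is the source of all savings.

\begin{lemma}\label{la:tail}
We have
\[
 \int\sum_{\substack{v\perp x\\ Q(v)\le R,\ Q(x)\le R/\lambda}}W_vW_x\,|F_v-P_xF_v|^2\le D^{-50}\|F\|^2 .
\]
\end{lemma}

\begin{proof}
Let $(v,x)$ satisfy the summation conditions at $\tau$. By Lemma~\ref{la:move} they hold at all points $T_x^{\xi,1}\tau$. For $m\ge B$ and $s=1/Q_\tau(x)\ge\lambda/R$ we have $4\pi ms(1-\lambda^{-1})\ge\kappa\eps$. A termwise comparison in \eqref{eq:parseval} gives
\[
 \big(A_x|F_v-P_xF_v|^2\big)(\tau)\le\lambda^k\eu^{-\kappa\eps}\,\big(A_x|F_v|^2\big)(T_x^{0,\lambda}\tau).
\]
By Lemma~\ref{la:weights}(iv), the value of $W_vW_x$ at any point $T_x^{\xi,1}\tau$ is at most $\lambda D^2$ times its value at any point $T_x^{\xi',\lambda}\tau$. Therefore
\[
 A_x\big(W_vW_x|F_v-P_xF_v|^2\big)(\tau)\le\lambda^{k+1}\eu^{-\kappa\eps}D^2\,A_x\big(W_vW_x|F_v|^2\big)(T_x^{0,\lambda}\tau).
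\]
At $T_x^{0,\lambda}\tau$ we have $Q(x)\le R$. Sum, integrate, and apply \eqref{eq:unfold} and Lemma~\ref{la:weights}(ii). The quantity to be estimated is then at most
\[
 \lambda^{\kappa+2}\eu^{-\kappa\eps}D^2\int\sum_{v\perp x,\ Q(x)\le R}W_vW_x|F_v|^2\le\lambda^2D^9\,(\lambda\eu^{-\eps})^\kappa\,\|F\|^2 .
\]
Finally, $\lambda^2\le D$, and $\log(1+\eps)\le\eps-\eps^2/3$ gives $(\lambda\eu^{-\eps})^\kappa\le D^{-60}$.
\end{proof}

As a first consequence, the norm is controlled by the short vectors. The absorption of a tail in this proof is in the spirit of Pollack's quantitative Sturm bound~\cite{Pol24}.

\begin{lemma}\label{la:sturm}
We have $\|F\|^2\le D^{13}\int\sum_{x\in S}W_x|F_x|^2$.
\end{lemma}

\begin{proof}
Write $\sum'$ for the sum over pairs $v\perp x$ with $Q(v)\le R$ and $x\in S$. Lemmas~\ref{la:head} and~\ref{la:weights}(iii) give
\[
 \|F\|^2\le2D^3\int{\sum}'\,W_vW_x|F_v|^2 .
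\]
By Lemma~\ref{la:commute}, $F_v=(F_v-P_xF_v)+P_vF_x$. The first term is covered by Lemma~\ref{la:tail}. For the second we average along $T_v^{\xi,1}$. This flow preserves $W_v$ and the summation conditions, and it changes $W_x$ by a factor of at most $D^2$. Since $A_v|P_vF_x|^2\le A_v|F_x|^2$, we get
\[
 \int{\sum}'\,W_vW_x|P_vF_x|^2\le D^2\int{\sum}'\,W_vW_x|F_x|^2\le D^9\int\sum_{x\in S}W_x|F_x|^2 .
\]
Altogether $\|F\|^2\le4D^{-47}\|F\|^2+4D^{12}\int\sum_{x\in S}W_x|F_x|^2$, which implies the claim.
\end{proof}

\subsection{Gluing the translates}

Equip $\HS_g$ with the K\"ahler form $\Omega=-i\partial\bar\partial\log\det y$. At $\tau=i1_g$ it equals $\frac i4\operatorname{tr}(d\tau\wedge d\bar\tau)$, and $\bar\partial\log Q(v_0)=d\bar\tau_{gg}/2i$ is a unit covector. By equivariance under $\Sp_{2g}(\R)$,
\begin{equation}\label{eq:grad}
 |\bar\partial\log Q(v)|=1\qquad\text{for all $v$ and $\tau$}.
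\end{equation}

We use H\"ormander's estimate in the following form~\cite[Th\'eor\`eme~4.1]{Dem82}. Let $(X,\Omega)$ be a complete K\"ahler manifold, and let $\mathcal E$ be a hermitian holomorphic vector bundle such that $\mathcal E\otimes K_X^{-1}$ has curvature form $\kappa\,\Omega\otimes\mathrm{id}$ with $\kappa>0$. Then every square integrable, $\bar\partial$-closed, $\mathcal E$-valued $(0,1)$-form $\psi$ equals $\bar\partial G$ for some $G$ with $\int_X|G|^2\le\kappa^{-1}\int_X|\psi|^2$.

\begin{lemma}\label{la:hormander}
Let $\tilde f$ be a smooth $\Gamma$-invariant function of weight $k$ and type $\rho$ such that $\int|\tilde f|^2$ and $\int|\bar\partial\tilde f|^2$ are finite. Then there is $f\in\M^{(g)}_k(\rho)$ with $\int|f-\tilde f|^2\le\kappa^{-1}\int|\bar\partial\tilde f|^2$.
\end{lemma}

\begin{proof}
The values of $\tilde f$ lie in $\rho_k$, on which the factor of automorphy descends to $\Sp_{2g}(\Z)$. It defines a hermitian bundle $\mathcal E$ of curvature $k\Omega\otimes\mathrm{id}$ on the quotient $X$ of $\HS_g$ by the principal congruence subgroup of level $3$. The manifold $X$ is complete, and $K_X$ has curvature $(g+1)\Omega$. Solve $\bar\partial G=\bar\partial\tilde f$ on $X$, and average $G$ over $\Sp_{2g}(\Z/3\Z)$, which does not increase its norm. Then $f=\tilde f-G$ is holomorphic and invariant. By the Koecher principle it is a modular form.
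\end{proof}

\begin{lemma}\label{la:glue}
There is a cusp form $f\in\Cusp^{(g)}_k(\rho)$ with $\int\sum_{w\in S}W_w|F_w-f|^2\le D^{-14}\|F\|^2$.
\end{lemma}

\begin{proof}
Normalize $\|F\|=1$. For $v\perp x$, Lemma~\ref{la:commute} gives
\[
 F_v-F_x=(F_v-P_xF_v)-(F_x-P_vF_x).
\]
By Lemma~\ref{la:tail}, therefore,
\[
 \int\sum_{v\perp x,\ Q(v),Q(x)\le R/\lambda}W_vW_x|F_v-F_x|^2\le4D^{-50}.
\]
For arbitrary $v,w\in S$ we use $|F_v-F_w|^2\le2|F_v-F_x|^2+2|F_w-F_x|^2$. Sum this with weights $W_x$ over the third set in Lemma~\ref{la:weights}(iii), and then sum over $v$ and $w$. In each term on the right, one of $v,w$ is absent and can be summed by Lemma~\ref{la:weights}(ii). We obtain
\begin{equation}\label{eq:close}
 \int\sum_{v,w\in S}W_vW_w|F_v-F_w|^2\le D^3\cdot4D^7\cdot4D^{-50}\le D^{-38}.
\end{equation}

Since $\log\lambda>\eps/2$, there is a smooth function $\chi:(0,\infty)\to[0,1]$ with $\chi=1$ on $(0,r]$, $\chi=0$ on $[\lambda r,\infty)$, and $|q\chi'(q)|\le2/\eps$. Put
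\[
 b_v=\frac{\chi(Q(v))}{|v|},\qquad b=\sum_vb_v,\qquad \tilde f=\frac1b\sum_vb_vF_v .
\]
These sums are locally finite, and only $v\in S$ contribute. The first case of Lemma~\ref{la:weights}(iii) gives $b\ge D^{-3}\Theta(\Lambda)/\sqrt r$. Together with \eqref{eq:grad}, this shows that
\begin{equation}\label{eq:partition}
 b_v/b\le D^3W_v,\qquad |\bar\partial b_v|/b\le3\eps^{-1}D^3W_v .
\end{equation}
The function $\tilde f$ is smooth and $\Gamma$-invariant. It is a convex combination of the $F_v$. Hence $\int|\tilde f|^2\le D^3$, and \eqref{eq:close} gives
\begin{equation}\label{eq:near}
 \int\sum_{w\in S}W_w|F_w-\tilde f|^2\le D^{-35}.
\end{equation}
We have $\bar\partial\tilde f=b^{-1}\sum_v(F_v-\tilde f)\,\bar\partial b_v$. By \eqref{eq:partition}, the Cauchy-Schwarz inequality, and Lemma~\ref{la:weights}(ii),
\[
 |\bar\partial\tilde f|^2\le9\eps^{-2}D^{13}\sum_{v\in S}W_v|F_v-\tilde f|^2 .
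\]
As $\kappa\ge9\eps^{-2}$, Lemma~\ref{la:hormander} and \eqref{eq:near} provide a modular form $f$ with $\int|f-\tilde f|^2\le D^{-22}$. Consequently
\[
 \int\sum_{w\in S}W_w|F_w-f|^2\le2D^{-35}+2D^7D^{-22}\le D^{-14}.
\]

It remains to see that $f$ is cuspidal. We have $\int\sum_{v\in S}W_v|f|^2\le D^7\int|f|^2<\infty$. Unfold this as in~\eqref{eq:norm}. The term of index $0$ contains the integral $\int_{1/(\lambda r)}^\infty W_{v_0}s^\kappa\,ds$, which diverges because $W_{v_0}$ is positive and nondecreasing. So the Fourier-Jacobi coefficient of $f$ of index $0$ vanishes.
\end{proof}

\begin{proposition}\label{prop:cusp}
Let $0<\eps\le\frac12$, let $\kappa=k-g-1\ge180g/\eps^2$, and let $B=(1+\eps)^2\eta_g\kappa/4\pi$. For every type $\rho$, every cuspidal element of $\FM^{(g,1)}_{k,<B}(\rho)$ is the truncation of a cusp form.
\end{proposition}

\begin{proof}
Suppose that $F$ is orthogonal to all truncations of cusp forms. Take $f$ as in Lemma~\ref{la:glue}, and put $F^*=F-P_{v_0}f$. Then $\|F\|\le\|F^*\|$ and $F^*_x=P_x(F_x-f)$. The flow $T_x^{\xi,1}$ preserves $W_x$ and the condition $x\in S$. So Lemma~\ref{la:sturm}, Parseval's identity, and Lemma~\ref{la:glue} give
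\[
 \|F^*\|^2\le D^{13}\int\sum_{x\in S}W_x|P_x(F_x-f)|^2\le D^{13}\int\sum_{x\in S}W_x|F_x-f|^2\le D^{-1}\|F\|^2 .
\]
Hence $F=0$.
\end{proof}

\section{Modularity of Symmetric Fourier-Jacobi Polynomials}\label{sec:mod}

We first remove the restrictions on weight and cuspidality. As in \cite{Bru15,BR15}, we multiply by auxiliary modular forms without common zeros.

\begin{lemma}\label{la:cogenus1}
If $k\ge0$ and \eqref{eq:B} holds, then $\M^{(g)}_k(\rho)\to\FM^{(g,1)}_{k,<B}(\rho)$ is bijective for every type $\rho$.
\end{lemma}

\begin{proof}
Injectivity follows from Lemma~\ref{la:order}. Put $k_i=k+i(2g+1)$, and let $n\ge1$ be minimal with $k_n-g-1\ge180g/\eps^2$. Then
\[
 k_{n+1}\le k+180g/\eps^2+5g+3<k+200g/\eps^2,
\]
so $B>\eta_gk_{n+1}/4\pi$. The precision $B'$ of Proposition~\ref{prop:cusp} in weight $k_n$ satisfies $\eta_gk_n/4\pi<B'\le B$. A cuspidal polynomial of weight $k_n$ and precision $B$ agrees with a cusp form below $B'$. By Lemma~\ref{la:order}, applied to the difference, it does so below $B$.

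We now descend, keeping the precision $B$. Let $0\le i<n$, and assume that all cuspidal polynomials of weight $k_{i+1}$, of all types, are modular. We show that every polynomial $F$ of weight $k_i$ is modular.

Let $E$ be a cusp form of weight $2g+1$ and any type. If $t=t'+t''$ with $t',t''\ge0$, then $t'[d]\le t[d]$ for all $d$. So the product formula for Fourier coefficients shows that the truncation of $F\otimes E$ is symmetric. It is also cuspidal, and hence it is the truncation of a modular form $f_E$. For two such forms $E$ and $E'$, the modular forms $f_E\otimes E'$ and $f_{E'}\otimes E$ of weight $k_{i+2}$ agree below $B$, up to the order of the factors. By Lemma~\ref{la:order} they are equal.

Given $\tau_0$, use Lemma~\ref{la:poincare}(i) to choose $E$ and a linear form $\ell$ with $\ell(E(\tau_0))\ne0$. Near $\tau_0$ put $f=(\mathrm{id}\otimes\ell)(f_E)/\ell(E)$. Then $f_{E'}=f\otimes E'$ near $\tau_0$ for all $E'$. This property determines $f$, so the local definitions glue to a holomorphic function on $\HS_g$, which is modular of weight $k_i$.

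Finally, fix $E\ne0$. The product $(F-P_{v_0}f)\otimes E$ vanishes below $B$. If its first factor were nonzero, the product would have order at most $\eta_gk_{i+1}/4\pi<B$ by Lemma~\ref{la:order}. Hence $F=P_{v_0}f$.
\end{proof}

To pass to higher cogenus we adapt the induction by formal theta expansions from~\cite{BR15}. The additional point is that the extended coefficients are again symmetric. This is why the precision is measured by Gram-Schmidt lengths.

\begin{lemma}\label{la:cogenus}
Let $2\le l<g$ and $h=g-l+1$. Assume that $\M^{(h)}_{k'}(\sigma)\to\FM^{(h,1)}_{k',<B}(\sigma)$ is bijective for all $k'\le k$ and all types $\sigma$. Then the natural map $\FM^{(g,l-1)}_{k,<B}(\rho)\to\FM^{(g,l)}_{k,<B}(\rho)$ is bijective.
\end{lemma}

\begin{proof}
The map exists because $\Gamma_l\subset\Gamma_{l-1}$, and because the lower right block of an element of $I_{l,B}$ lies in $I_{l-1,B}$. Let $F=(\phi_m)$ have cogenus $l$. Fix $m'\in I_{l-1,B}$, and use the notation of Section~\ref{ssec:theta} for this index. Put $V=\R\be_{h+1}+\dots+\R\be_g$. If $t$ has lower right block $m'$, then $n(t)$ is the form on $\R^g/V$ that measures the squared $t$-distance to $V$. The lower right $l\times l$ block $m$ of $t$ satisfies $d_1(m)=n(t)[\be_h]$. So $m\in I_{l,B}$ if and only if $n(t)[\be_h]<B$.

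For $0\le j<B$, let $\Psi_j$ be the formal sum of all $\phi_m$ such that $m$ has lower right block $m'$ and $d_1(m)=j$. It is invariant under integral translations, and by \eqref{eq:sym} under all of $H$. For fixed $x$, the matrices $t(n,x)$ with $n[\be_h]=j$ share their lower right $l\times l$ block, so they index a subseries of a single $\phi_m$. Hence $\Psi_j$ and $\Psi_j^\flat$ converge absolutely.

Each $\phi_m$ is invariant under $\Gamma_l$, which contains the cogenus $1$ Jacobi group of $\Mp_{2h}(\Z)$. So $\Psi_j^\flat$ is a Jacobi form of index $j$, weight $k-\frac12\rk m'$, and type $\sigma$. Condition \eqref{eq:sym} for $\GL_h(\Z)\times\{1\}$ says that $\sum_{j<B}\Psi_j^\flat$ is symmetric. By assumption it is the truncation of a unique modular form. In other words, there is a unique Jacobi form $\psi_{m'}$ of index $m'$ with $c(\psi_{m'};t)=c(F;t)$ whenever $n(t)[\be_h]<B$. This proves injectivity. Both sides are symmetric under $\GL_h(\Z)\times\{1\}$, so more generally
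\begin{equation}\label{eq:agree}
 c(\psi_{m'};t)=c(F;t)\qquad\text{if $n(t)[d]<B$ for some $0\ne d\in\Z^h$}.
\end{equation}

It remains to verify \eqref{eq:sym} for the family $(\psi_{m'})$. Let $t$ and $t[u]$ have lower right blocks $m',m''\in I_{l-1,B}$.

Suppose first that $uV=V$. Then $\rot(u)$ normalizes $\Gamma_{l-1}$, and $\psi_{m'}|\rot(u)$ is a Jacobi form of index $m''$. The hypothesis in \eqref{eq:agree} is preserved by $u$. By the symmetry of $F$, the form $\psi_{m'}|\rot(u)$ therefore has the property that characterizes $\psi_{m''}$, and the two are equal.

Suppose next that $uV\ne V$. Let $i>h$ be maximal with $u\be_i\notin V$. Then $V$ contains $u\be_{i+1},\dots,u\be_g$. So the squared $t$-distance from $u\be_i$ to $V$ is at most $d_{i-h}(m'')<B$, and \eqref{eq:agree} applies to $t$. The same argument with $u^{-1}$ shows that it applies to $t[u]$. The required identity is now an instance of the symmetry of $F$.
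\end{proof}

Condition~\eqref{eq:B} persists when $g$ or $k$ is lowered, and all spaces vanish in negative weight. So the last two lemmas prove bijectivity under~\eqref{eq:B} in every cogenus. We recover the main theorem of~\cite{BR15}.

\begin{corollary}[Bruinier and Westerholt-Raum]\label{cor:formal}
Every symmetric formal Fourier-Jacobi series of cogenus $1\le l<g$ is the expansion of a Siegel modular form.
\end{corollary}

\begin{proof}
For all large $B$, its truncation comes from a modular form. By injectivity this form does not depend on $B$. Every index lies in $I_{l,B}$ for large $B$.
\end{proof}

For small weights no lower bound on the precision is needed. We use the theorem on singular weights~\cite{Fre91}: the Fourier expansion of a modular form of genus $h$ and weight less than $h/2$ is supported on degenerate matrices. It applies to all types, by the congruence subgroup property if $h\ge2$, and because such forms are constant if $h=1$.

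\begin{lemma}\label{la:singular}
If $2k<g-1$, then $\M^{(g)}_k(\rho)\to\FM^{(g,1)}_{k,<B}(\rho)$ is bijective for every $B>0$.
\end{lemma}

\begin{proof}
A modular form of weight $k$ is supported on degenerate $t$, so it is determined by $\phi_0$. Conversely, let $F$ be a polynomial. The theta decompositions of the $\phi_m$ have genus $g-1$ and singular weight. So $c(F;t)\ne0$ implies that $t$ is degenerate, and that $\rk t\le g-2$ if $t[\be_g]=0$. Every degenerate $t$ is equivalent to one with $t[\be_g]=0$. Hence $c(F;t)$ is defined for all degenerate $t$ and vanishes unless $\rk t\le g-2$. Extend it by zero to all $t\ge0$. The resulting formal series satisfies \eqref{eq:sym} for all $t$ and $u$.

Consider its coefficients in cogenus $g-1$. Those of nondegenerate index vanish. If the last diagonal entry of the index is $0$, the coefficient is a Fourier-Jacobi coefficient of $\phi_0$, and thus a Jacobi form. Every degenerate index is equivalent to such an index under $\GL_{g-1}(\Z)$. Hence all coefficients are Jacobi forms, and Corollary~\ref{cor:formal} applies.
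\end{proof}

\begin{theorem}\label{thm:general}
Let $1\le l<g$, let $0\le k\in\frac12\Z$, and let $\rho$ be a finite dimensional representation of $\Mp_{2g}(\Z)$ with finite image. If \eqref{eq:A} or \eqref{eq:B} holds, then truncation is an isomorphism
\[
 \M^{(g)}_k(\rho)\longrightarrow\FM^{(g,l)}_{k,<B}(\rho).
\]
\end{theorem}

\begin{proof}
Only \eqref{eq:A} remains. It also persists when $g$ or $k$ is lowered, so by Lemma~\ref{la:cogenus} we may take $l=1$. If $2k<g-1$, use Lemma~\ref{la:singular}. Otherwise $k\ge\frac12$ and $g\le4k$. For $\eps=\frac12$, the right hand side of \eqref{eq:B} is then at most
\[
 \frac{27}{32\pi}\,g\,(k+800g)\le\frac{27\cdot3201}{32\pi}\,gk<900\,gk ,
\]
and Lemma~\ref{la:cogenus1} applies.
\end{proof}

\section{Applications and Possible Extensions}\label{sec:appl}

\subsection{Computation of Siegel modular forms}

Let $B>900gk$. By Theorem~\ref{thm:general} and Lemma~\ref{la:swap}, the space $\M^{(g)}_k(\rho)$ is identified with the space of sums $\sum_{m<B}\phi_m$ of Jacobi forms that are invariant under $\rot(-1)$ and satisfy
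\begin{equation}\label{eq:finite}
 \phi_{m'}|\rot(u_0)=\phi_{\tilde m'}
\end{equation}
for the finitely many $2\times2$ indices $m'$ with both diagonal entries below $B$. Here $\phi_{m'}$ is the coefficient of the sum in cogenus $2$, and $\tilde m'$ is $m'$ with its diagonal entries exchanged.

By the theta decomposition, the unknowns $\phi_m$ are modular forms of genus $g-1$ of explicit types. Each equation~\eqref{eq:finite} is an identity between modular forms of genus $g-2$, or between two vectors if $g=2$. Suppose that bases of these spaces are known, with Fourier coefficients available to any precision. Then one can find finitely many coefficients on which each basis is linearly independent. So \eqref{eq:finite} becomes a finite linear system, and its solutions give the dimension and a basis of $\M^{(g)}_k(\rho)$. Any further Fourier coefficient is obtained by increasing $B$. Induction on $g$ proves the corollary in the introduction.

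\subsection{The optimal constant}

We have not determined the exact growth of $\limsup_kB(g,k)/k$. The factor $1.744$ between our two bounds is the ratio between the Kabatiansky-Levenshtein and the Minkowski-Hlawka bounds for $\gamma_{2g}$. Any asymptotic improvement of the former carries over to~\eqref{eq:B}. If the latter is asymptotically sharp, then our theorems give $\limsup_kB(g,k)/k\sim g/(4\pi^2\eu)$. We do not know whether this holds unconditionally. The constants $900$, $200$, and $6000$ have not been optimized.

\end{document}
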